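\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Sit}[Thm]{Situation}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Der}{\operatorname{Der}}
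\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\coeff}{\operatorname{coeff}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\title[Minimal log discrepancies of foliations]{Minimal log discrepancies of foliations via rational curves on stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Shokurov's boundedness conjecture in the setting of foliations: on a normal complex variety, the minimal log discrepancy of a foliation of rank $r$ is at most $r$. Algebraic integrability is not assumed. The same method gives sharp bounds for adjoint foliated structures and for the poles of contravariant tensors.
\end{abstract}
\maketitle

\section{Introduction}
All varieties in this paper are defined over $\CC$.

Minimal log discrepancies measure singularities in the minimal model program (MMP). Shokurov \cite{sh88} conjectured that they are bounded by the dimension, and this was recently proved:

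\begin{Thm}[Landi \cite{la26}]\label{landi}
Let $(X,\Delta)$ be a log pair and $x\in X$ a closed point. Then $\mld_x(X,\Delta)\leq \dim X$, and the inequality is strict if $x\in\Supp\Delta$.
\end{Thm}

Landi deduces this from the semicontinuity of minimal log discrepancies, which he proves by motivic integration on Artin stacks. Semicontinuity had been obtained from arc spaces for smooth varieties \cite{emy03}, local complete intersections \cite{em04} and quotient singularities \cite{na16}. In these arguments the discrepancy enters through the change of variables formula, as the order of a Jacobian determinant.

A foliation $\mF$ also has a canonical class $K_\mF$, and its discrepancies define the singularities of the foliated MMP (see \cite{mc08}, \cite{cs21}, \cite{c24}). Foliated minimal log discrepancies have been studied on surfaces by Y.-A. Chen \cite{ch21} and Liu, Meng and Xie \cite{lmx24}, and through tangential arcs by Corr\^ea \cite{co26}. At a general closed point the minimal log discrepancy equals the rank of $\mF$. The foliated form of Shokurov's conjecture therefore asks whether the rank is always an upper bound. If $X$ is smooth, one blow-up answers the question. If $X$ is singular, we know of no earlier bound, sharp or not, that covers foliations of arbitrary rank. The foliated discrepancy is not the order of the Jacobian of a resolution. Moreover, in dimension greater than three neither reduction of singularities nor the MMP is known for general foliations.

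Here we answer the question without modifying the foliation at all. A rational curve on a Deligne--Mumford stack gives a formal surface through the singular point. We deform this surface until one of its axes is a sufficiently general arc. That arc determines a divisor which works for all foliations at once. The results are as follows.

\begin{Thm}[=Theorem~\ref{fol}]\label{1fol}
Let $(\mF,\Delta)$ be a foliated pair of rank $r$ on a normal variety $X$, and let $x\in X$ be a point of codimension $c\geq 1$. Then
\[ \mld_x(\mF,\Delta)\leq \min(r,c), \]
and the inequality is strict if $x\in\Supp\Delta$.
\end{Thm}

\begin{Thm}[=Theorem~\ref{adj}]\label{1adj}
Let $(\mF,\Delta,\lambda)$ be an adjoint foliated structure of rank $r$ on a normal variety $X$, and let $x\in X$ be a point of codimension $c\geq 1$. Then
\[ \mld_x(\mF,\Delta,\lambda)\leq \lambda\min(r,c)+(1-\lambda)c, \]
and the inequality is strict if $x\in\Supp\Delta$.
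\end{Thm}

Behind both theorems is a statement about the tangent sheaf of $X$.

\begin{Thm}[=Theorem~\ref{tensor}]\label{1tensor}
Let $X$ be a normal variety and $x\in X$ a point of codimension $c\geq 1$. There is a divisor $E$ over $X$ with center $x$ such that every tensor $\sigma$ of type $(r_1,\dots,r_l)$ which is regular at $x$ has logarithmic pole order
\[ p_E(\sigma)\leq \sum_{j=1}^l\min(r_j,c). \]
\end{Thm}

\begin{Rem}
All three bounds are sharp (Remark~\ref{sharp}). The Lie bracket is never used, so Theorems~\ref{1fol} and~\ref{1adj} hold for distributions. The case $\mF=T_X$ contains Theorem~\ref{landi}, on which our proof does not depend. We do not characterize equality, and we do not prove semicontinuity for foliations.
\end{Rem}

Besides the usual MMP \cite{bchm}, we rely on two results, stated as Theorems~\ref{xu} and~\ref{cp}. One is the existence of free rational curves on log Fano orbifolds, from a recent preprint of Z.~Xu \cite{zx26} which builds on \cite{ct26}. The other is the semipositivity theorem of Campana and P\u{a}un \cite{cp19}.

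\subsection{Setting}
Let $X$ be a normal variety of dimension $n$ with function field $K$, and put $T_K=\Der_\CC(K)$. A \emph{point} of $X$ is a scheme-theoretic point other than the generic one. We write $X_{reg}$ and $X_{sing}$ for the smooth and singular loci, and follow \cite{km98} for singularities of pairs.

\begin{Def}\hfill
\begin{enumerate}
\item A \emph{distribution} of rank $r\geq1$ is a saturated subsheaf $\mF\subset T_X$ of rank $r$. It is a \emph{foliation} if it is closed under the Lie bracket. It induces a distribution $\mF_Y$ on every normal birational model $Y$.
\item Fix a generator $\theta_\mF\in\bigwedge^rT_K$ of the determinant of the generic fiber of $\mF$. We put $K_{\mF_Y}=-\dv(\theta_\mF)$, where $\theta_\mF$ is viewed as a rational section of $\det\mF_Y$.
\item For a prime divisor $E\subset Y$, let $\epsilon_\mF(E)=0$ if $\mF_Y$ is tangent to $E$ at its generic point, and $\epsilon_\mF(E)=1$ otherwise.
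\end{enumerate}
\end{Def}

\begin{Def}[cf.\ \cite{c24}]
An \emph{adjoint foliated structure} $(\mF,\Delta,\lambda)$ consists of a foliation $\mF$, an effective $\RR$-divisor $\Delta$ and a number $\lambda\in[0,1]$ such that $\lambda K_\mF+(1-\lambda)K_X+\Delta$ is $\RR$-Cartier. For a birational morphism $\pi:Y\to X$ with $Y$ normal, write
\[ \lambda K_{\mF_Y}+(1-\lambda)K_Y+\Delta_Y=\pi^*(\lambda K_\mF+(1-\lambda)K_X+\Delta). \]
The \emph{log discrepancy} of a prime divisor $E\subset Y$ is
\[ a(E;\mF,\Delta,\lambda)=\lambda\,\epsilon_\mF(E)+(1-\lambda)-\coeff_E\Delta_Y. \]
Its infimum over all $E$ with center $x$ is $\mld_x(\mF,\Delta,\lambda)$. A \emph{foliated pair} $(\mF,\Delta)$ is the case $\lambda=1$, and then we omit $\lambda$.
\end{Def}

\begin{Def}
A \emph{tensor of type} $(r_1,\dots,r_l)$ is a nonzero element
\[ \textstyle\sigma\in\bigwedge^{r_1}T_K\otimes\cdots\otimes\bigwedge^{r_l}T_K. \]
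It is \emph{regular} at $x$ if it has no pole along any prime divisor of $X$ through $x$. For a divisor $E$ over $X$ with valuation ring $\mO_E$, let $\Theta_E\subset T_K$ be the module of derivations preserving $\mO_E$ and its maximal ideal. If $z_1,\dots,z_n$ are local coordinates with $E=\{z_1=0\}$, then $\Theta_E$ has the basis $z_1\partial_{z_1},\partial_{z_2},\dots,\partial_{z_n}$. The \emph{logarithmic pole order} $p_E(\sigma)$ is the maximum of $-\ord_E$ on the coordinates of $\sigma$ with respect to a basis of $\Theta_E$.
\end{Def}

\section{Tensors and discrepancies}
We first express log discrepancies as pole orders.

\begin{Lem}\label{dict}
Let $\mF_1,\dots,\mF_l$ be distributions, $g\in K^*$, and $\sigma=g\,\theta_{\mF_1}\otimes\cdots\otimes\theta_{\mF_l}$. Let $Y$ be a normal birational model of $X$.
\begin{enumerate}
\item The tensor $\sigma$ is regular at $y\in Y$ if and only if $\dv(g)-\sum_jK_{\mF_{j,Y}}$ is effective near $y$.
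\item For a prime divisor $E\subset Y$ we have
\[ p_E(\sigma)=\sum_j\bigl(\epsilon_{\mF_j}(E)+\coeff_EK_{\mF_{j,Y}}\bigr)-\ord_Eg. \]
\end{enumerate}
\end{Lem}
\begin{proof}
Part (1) holds because a saturated subsheaf of $T_Y$ is a subbundle in codimension one. Since $p_E$ is additive on tensor products, it is enough to prove (2) for $\sigma=\theta_\mF$. Let $V\subset T_K$ be the generic fiber of $\mF$. The lattice $\Theta_E$ has colength one in the stalk $T_{Y,E}$, so $V\cap\Theta_E$ has colength $\epsilon_\mF(E)$ in $V\cap T_{Y,E}$. A generator $\theta_0$ of $\det(V\cap\Theta_E)$ therefore vanishes to order $\epsilon_\mF(E)$ as a section of $\det\mF_Y$. Also $p_E(\theta_0)=0$, because $V\cap\Theta_E$ is a direct summand of $\Theta_E$. If $\theta_\mF=h\theta_0$, both sides of (2) equal $-\ord_Eh$.
\end{proof}

\begin{Cor}\label{index}
If $NK_{\mF_Y}=\dv(g)$ near $y$, with $N>0$, then $\sigma=g\,\theta_\mF^{\otimes N}$ is regular at $y$, and $p_E(\sigma)=N\,a(E;\mF_Y,0)$ for every $E$ with center $y$. \qed
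\end{Cor}

\begin{Rem}\label{sharp}
Let $X=\Af^n$, $\theta_\mF=\partial_{x_1}\wedge\dots\wedge\partial_{x_r}$, and let $x$ be the generic point of $\{x_1=\dots=x_c=0\}$. Put $b=\min(r,c)$. For any $E$ with center $x$, the forms $dx_i$ and $dx_i/x_i$ map $\Theta_E$ to $\mO_E$. Pairing $\theta_\mF$ with $dx_1\wedge\dots\wedge dx_r/(x_1\cdots x_b)$ gives $p_E(\theta_\mF)\geq b$. This applies to $T_X$ and to tensor products as well, so the three bounds of the introduction are attained.
\end{Rem}

\section{Rational curves on stacks}

\subsection{Boundary divisors and Deligne--Mumford stacks}
Let $(V,D)$ be a dlt pair with \emph{standard} coefficients, that is, coefficients equal to $1$ or to $1-1/m$ with $m$ a positive integer. Let $V^\circ\subset V$ be an open set on which the pair is snc and whose complement has codimension at least two. By a \emph{root stack} of $(V,D)$ we mean the stack $\mV\to V^\circ$ obtained by taking the $m$-th root along each component of coefficient $1-1/m$. The preimage of $\lfloor D\rfloor$ is denoted by $\mD$.

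As in Chen and Tseng \cite{ct09}, we control the deformations of curves through quotient singularities by passing to a smooth stack.

\begin{Prop}\label{stack}
Let $(Y,B)$ be a dlt pair with $B$ reduced, and let $S$ be a component of $B$. Write $(K_Y+B)|_S=K_S+D$. Then $(S,D)$ is dlt with standard coefficients, and it is klt if $(Y,B)$ is plt. There are an open set $Y^\circ\subset Y$ and a smooth Deligne--Mumford stack $\mY$ with coarse moduli space $Y^\circ$ such that
\begin{enumerate}
\item $Y^\circ\setminus S$ is smooth, and $\mY\to Y^\circ$ is an isomorphism over $Y^\circ_{reg}$;
\item the reduced preimage $\mB$ of $B$ is snc, and the reduced preimage $\mS$ of $S$ is a root stack of $(S,D)$;
\item there is an exact sequence
\[ 0\to\mO_\mS\to T_\mY(-\log\mB)|_\mS\to T_\mS(-\log\mD)\to0. \]
\end{enumerate}
\end{Prop}
\begin{proof}
The first assertion is adjunction, see \cite{ko13}, Chapter 4. At a general point of a prime divisor of $S$, the pair $(Y,B)$ is either snc or \'etale locally isomorphic to $(\Af^2,\{z_1=0\})/\mu_m\times\Af^{n-2}$, with $\mu_m$ acting diagonally and freely outside the origin. In the second case the divisor has coefficient $1-1/m$ in $D$. See \cite{k92}, Proposition 16.6, and \cite{gkkp}, Proposition 9.3. Take for $Y^\circ$ a small neighborhood of the points of codimension at most one in $S$. Let $\mY$ be the smooth stack isomorphic to $Y^\circ$ in codimension one (\cite{vi89}, Proposition 2.8; \cite{ct09}). Then (1) and (2) can be read off from the local models, and (3) is dual to the residue sequence.
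\end{proof}

\subsection{Positivity}
The next statement is the klt case of \cite{zx26}, Theorem 3.1.

\begin{Thm}[Z.~Xu]\label{xu}
Let $(V,D)$ be a projective klt pair of positive dimension with standard coefficients and $-(K_V+D)$ ample. Then every root stack $\mV$ of $(V,D)$ admits a morphism $h:\PP^1\to\mV$ such that $\PP^1\to V$ is nonconstant and $h^*T_\mV$ is globally generated.
\end{Thm}

\begin{Thm}[Campana--P\u{a}un \cite{cp19}, Theorem 1.3]\label{cp}
Let $W$ be a smooth projective variety and $D_W$ a $\QQ$-divisor with snc support and coefficients in $[0,1]$. Assume that $K_W+D_W$ is pseudo-effective. Let $\nu:W'\to W$ be a Kawamata cover adapted to $D_W$, and let $\mQ$ be a torsion free quotient of a tensor power of the orbifold cotangent bundle $\nu^*\Omega^1(W,D_W)$. Then $c_1(\mQ)\cdot\nu^*\alpha\geq0$ for every movable curve class $\alpha$ on $W$.
\end{Thm}

\begin{Cor}\label{semi}
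Let $(V,D)$ be a projective dlt pair of positive dimension with standard coefficients and $K_V+D$ pseudo-effective. Let $\mL$ be a line bundle on a root stack $\mV$. If $T_\mV(-\log\mD)^{\otimes j}\otimes\mL$ has a nonzero section for some $j\geq0$, then $\mL$ has nonnegative degree over a general complete intersection curve $C\subset V$.
\end{Cor}
\begin{proof}
Take a log resolution $W\to V$ which is an isomorphism over $V^\circ$. Let $D_W$ be the strict transform of $D$ plus the reduced exceptional divisor. Then $K_W+D_W$ is pseudo-effective. Over $V^\circ$ an adapted cover $\nu$ factors through $\mV$, and $\nu^*\Omega^1(W,D_W)$ is the pull back of $\Omega^1_\mV(\log\mD)$. The section thus defines a rank one quotient $\mQ$ of $(\nu^*\Omega^1(W,D_W))^{\otimes j}$ which embeds, over $V^\circ$, in the pull back of $\mL$. The curve $C$ lies in $V^\circ$ and is movable on $W$, so Theorem~\ref{cp} applies.
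\end{proof}

\subsection{Wedges}
Maps from a formal smooth surface were named wedges by Lejeune-Jalabert \cite{lj80}. We need wedges which meet the singular locus as little as possible.

\begin{Def}
Let $k\supset\CC$ be a field. A \emph{good wedge} at $y\in Y$ over $k$ is a $\CC$-morphism $\Spec k[[s,t]]\to Y$ which sends the closed point to $y$ and all other points to $Y_{reg}$.
\end{Def}

\begin{Prop}\label{wedge}
Let $Y$ be a klt variety, $y\in Y$ a point, and $\kappa$ an algebraic closure of its residue field. Then there is a good wedge at $y$ over $\kappa$.
\end{Prop}
\begin{proof}
The field $\kappa$ is abstractly isomorphic to $\CC$. After base change to $\kappa$ we may therefore assume that $y$ is closed and $\kappa=\CC$. If $y$ is a smooth point, the constant map is a good wedge. Assume that $y$ is singular.

By \cite{xu14}, Lemma 1, there is a projective birational morphism $Z\to Y$, an isomorphism over $Y\setminus\{y\}$, whose fiber over $y$ is a prime divisor $S$ such that $(Z,S)$ is plt and $-S$ is $\QQ$-Cartier and relatively ample. Over $Y$ the divisor $K_Z+S$ is a positive multiple of $S$, so $(S,D)$ is klt and $-(K_S+D)$ is ample. Let $\mS\subset\mZ$ be the stacks of Proposition~\ref{stack}, and let $h:\PP^1\to\mS$ be given by Theorem~\ref{xu}. Then $h^*\mO_\mZ(\mS)\cong\mO(-d)$ with $d>0$. By Proposition~\ref{stack}(3),
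\begin{equation}\label{van}
H^1\bigl(\PP^1,h^*T_\mZ(-\log\mS)\otimes\mO(j)\bigr)=0\quad\text{for all }j\geq0.
\end{equation}

Let $\Sigma$ be the blow-up of $\Spec\CC[[s,t]]$ at the closed point, and identify its exceptional curve $C$ with $\PP^1$. The divisors $\mS$ and $dC$ define morphisms $\mZ\to[\Af^1/\Gm]$ and $\Sigma\to[\Af^1/\Gm]$. The first is smooth, with relative tangent bundle $T_\mZ(-\log\mS)$. An isomorphism $h^*\mO_\mZ(\mS)\cong\mO_C(dC)$ makes $h$ a morphism over $[\Af^1/\Gm]$. The obstruction to extending such a morphism from the thickening $jC$ to $(j+1)C$ lies in the group (\ref{van}). Hence there are compatible morphisms $jC\to\mZ$ for all $j$, under which $\mS$ pulls back to $dC$. Composing with $\mZ\to Y$ gives a local homomorphism
\[ \mO_{Y,y}\to\varprojlim H^0(jC,\mO_{jC})=\CC[[s,t]]. \]

Let $I$ be the ideal of $Y_{sing}$. By Proposition~\ref{stack}(1) we have $I\mO_\mZ\supset\mO_\mZ(-m\mS)$ for some $m$. Thus $I\mO_\Sigma+\mO_\Sigma(-jC)\supset\mO_\Sigma(-mdC)$ for all $j$. All closed points of $\Sigma$ lie on $C$, so Nakayama's lemma gives $I\mO_\Sigma\supset\mO_\Sigma(-mdC)$. Therefore $\Sigma\setminus C$ maps to $Y_{reg}$.
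\end{proof}

\section{Deformations}
For a field $k$, we let derivations of $k$ act on power series over $k$ coefficient by coefficient. The purpose of this section is to make a good wedge so general that differentiating its coefficients accounts for all first order deformations which fix the axis $t=0$.

\begin{Prop}\label{generic}
Let $Y$ be a normal affine variety and $\varphi$ a good wedge at $y\in Y$ over a field $\kappa$. Then there are a finitely generated extension $k$ of $\kappa$ and a good wedge $\psi:\Spec k[[\varpi,t]]\to Y$ at $y$ with the following properties.
\begin{enumerate}
\item For $g\in\mO(Y)$, the series $\psi^*g \bmod\varpi$ is algebraic over $k(t)$.
\item Let $M=\Der_\CC(\mO(Y),k[[\varpi,t]])$, the module of derivations along $\psi$. Then $tM$ is generated by the derivations $\partial\circ\psi^*$ with $\partial\in\Der_\kappa(k)$.
\end{enumerate}
\end{Prop}

We use a parameter space of finite type, modeled on Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{dr02}. Property (2) is a form of Thom's $a_f$ condition for maps to a curve (compare \cite{hi77}), which we verify directly.

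\begin{Sit}\label{sit}
The generic points of the axes $s=0$ and $t=0$ map under $\varphi$ to $Y_{reg}$. A general linear projection gives $x_1,\dots,x_{n+1}\in\mO(Y)$ which exhibit $Y$ as the normalization of a hypersurface $\{f=0\}\subset\Af^{n+1}$. Here $f$ is monic in $x_{n+1}$, and $f'=\partial f/\partial x_{n+1}$ vanishes at neither of these two points. Over $\{f'\neq0\}$ the hypersurface is \'etale over $\Af^n$ and equal to $Y$.

The function $f'$ lies in the conductor of the normalization. It follows from the quotient rule that the derivations $(f')^3\partial/\partial x_j$ of the function field, $1\leq j\leq n$, preserve $\mO(Y)$. Let $g_1,\dots,g_m$ generate the ideal of $Y_{sing}$, and choose polynomials $G_i$ with $G_i(x)=f'g_i$.

Put $A=\kappa[[s]]$ and $F=\kappa((s))$. By Weierstrass preparation, $\varphi^*f'$ is a unit of $A[[t]]$ times a monic polynomial $q^0\in A[t]$ with $q^0\equiv t^e \bmod s$. Let $H$ be the affine $A$-scheme of finite type whose points are pairs $(q,u)$, with $q$ a monic polynomial in $t$ of degree $e$ and $u=(u_1,\dots,u_{n+1})$ a tuple of polynomials of degree at most $3e+1$, such that
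\begin{enumerate}
\item[(H1)] $u(0)=(\varphi^*x)|_{t=0}$;
\item[(H2)] $tq^3$ divides $f(u)$, and $q$ divides $f'(u)$ and every $G_i(u)$;
\item[(H3)] $w=f'(u)/q$ is invertible modulo $tq$.
\end{enumerate}
We write $w_i=G_i(u)/q$.
\end{Sit}

\begin{Lem}\label{comp}
In Situation~\ref{sit} there is an irreducible component $H_1$ of $H$ which meets both fibers over $\Spec A$, and at whose generic point $q,w_1,\dots,w_m$ have no common root.
\end{Lem}
\begin{proof}
Let $u^0$ be the remainder of $\varphi^*x$ under Weierstrass division by $t(q^0)^3$. Then $(q^0,u^0)$ is an $A$-point of $H$. In $A[t]/(q^0)=A[[t]]/(q^0)$ the corresponding $w_i$ are unit multiples of the $\varphi^*g_i$. Since $\varphi$ is good, the ideal they generate contains a power of $s$. So $q^0$ and the $w_i$ have no common root over $F$. This condition is open on $H$, because $q$ is monic. Any component containing the $A$-point will do.
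\end{proof}

Give $H_1$ its reduced structure, and let $F(H_1)$ be its function field. A component $Z$ of the special fiber of $H_1$ has the same dimension $b$ as the generic fiber. Choose $\tau_1,\dots,\tau_b\in\mO(H_1)$ restricting to a transcendence basis of the function field of $Z$ over $\kappa$. They are then a transcendence basis of $F(H_1)$ over $F$. A valuation of $F(H_1)$ centered at the generic point of $Z$ restricts to the $s$-adic Gauss valuation on $F(\tau)$. The completion of $F(H_1)$ is a finite extension of $\kappa(\tau)((s))$. Puiseux's theorem now gives inclusions
\begin{equation}\label{R}
\mO(H_1)\subset R=k[[\varpi]],\qquad F(H_1)\subset L=k((\varpi)),
\end{equation}
where $k$ is finite over $\kappa(\tau)$ and $s$ is a power of $\varpi$. Let $\partial_i\in\Der_\kappa(k)$ extend $\partial/\partial\tau_i$. Acting on $L$, it kills $F$. Hence every $F$-derivation $\delta:F(H_1)\to L$ satisfies
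\begin{equation}\label{chain}
\delta=\sum_i\delta(\tau_i)\,\partial_i.
\end{equation}

From now on $(q,u)$ is the $R$-point of $H$ given by (\ref{R}). Let $\Gamma_R\subset\Gamma_L$ be the $(tq)$-adic completions of $R[t]\subset L[t]$. By Hensel's lemma $q=q_0q_1$ with $q_0,q_1$ monic, $q_0$ congruent to a power of $t$ modulo $\varpi$, and $q_1(0)$ a unit. Then $tq_0$ and $q_1$ are comaximal, and the $(tq_0)$-adic completion of $R[t]$ is $R[[t]]$. Thus $R[[t]]=k[[\varpi,t]]$ is a direct factor of $\Gamma_R$.

\begin{Lem}\label{newton}
There is a homomorphism $\Psi:\mO(Y)\to\Gamma_R$ such that
\begin{enumerate}
\item $\Psi(x_j)=u_j$ for $j\leq n$, and $\Psi(x_{n+1})=u_{n+1}+tq^2\eta$ with $\eta\in\Gamma_R$;
\item $\Psi(f')$ is $q$ times a unit, and $\Psi\equiv\varphi^*$ modulo $t$;
\item the preimage of $Y_{sing}$ in $\Spec\Gamma_R$ is contained in $\{q=\varpi=0\}$.
\end{enumerate}
\end{Lem}
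\begin{proof}
Write $f(u)=tq^3v$. By Taylor's formula,
\[ f(u_1,\dots,u_n,u_{n+1}+tq^2\eta)=tq^3\bigl(v+w\eta+tq\,\eta^2\Phi(\eta)\bigr) \]
for a polynomial $\Phi$ over $R[t]$. By (H3), $w$ is a unit of $\Gamma_R$, so successive approximation gives $\eta\in\Gamma_R$ for which the right side vanishes. This is a $\Gamma_R$-point of the hypersurface at which $f'$ is $q$ times a unit. The ring $\Gamma_R$ is regular and $q$ is not a zero divisor in it, so the point lifts to the normalization $Y$. Modulo $t$ it agrees with $\varphi$, by (H1) and because $\varphi^*f'$ is nonzero on the axis $t=0$.

We have $\Psi(f')\Psi(g_i)\equiv qw_i \bmod q^2$, so $\Psi(g_i)$ is a unit multiple of $w_i$ modulo $q$. A prime of $\Gamma_R$ lying over $Y_{sing}$ therefore contains $q$ and all $w_i$. By Lemma~\ref{comp} it contains a nonzero element of $R$, and hence $\varpi$.
\end{proof}

\begin{Lem}\label{tangent}
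Let $\xi\in t\Der_\CC(\mO(Y),\Gamma_R)$ be a derivation along $\Psi$ such that $\xi(x_1),\dots,\xi(x_n)$ are polynomials in $t$ of degree at most $3e+1$. Then there are $c_1,\dots,c_b\in R$ with $\xi(x_j)=\sum_ic_i\,\partial_iu_j$ for all $j\leq n$.
\end{Lem}
\begin{proof}
We first integrate $\xi$ to a homomorphism $\Psi_\varepsilon:\mO(Y)\to\Gamma_L[[\varepsilon]]$ such that
\[ \Psi_\varepsilon\equiv\Psi+\varepsilon\xi \bmod\varepsilon^2,\qquad \Psi_\varepsilon\equiv\Psi \bmod t, \]
and such that $\Psi_\varepsilon(x_j)$ is a polynomial in $t$ of degree at most $3e+1$ for $j\leq n$. Suppose that this is done modulo $\varepsilon^i$, $i\geq2$. Together with the prescribed value modulo $t$, it determines a homomorphism modulo $(\varepsilon^{i+1},t\varepsilon^i)$. By Lemma~\ref{newton}(3), $\Spec\Gamma_L$ maps to $Y_{reg}$, so this homomorphism lifts modulo $\varepsilon^{i+1}$. We may alter the lift by $t\varepsilon^i$ times any $\Gamma_L$-combination of the derivations $(f')^3\partial/\partial x_j$. In this way we replace the coefficient of $\varepsilon^i$ in the image of $x_j$ by its remainder modulo $tq^3$, which completes the induction.

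Next we turn $\Psi_\varepsilon$ into a point of $H$. The quotient $\Gamma_L[[\varepsilon]]/(\Psi_\varepsilon(f'))$ is $\varepsilon$-adically complete, has no $\varepsilon$-torsion, and reduces to $L[t]/(q)$ modulo $\varepsilon$. So it is free over $L[[\varepsilon]]$ with basis $1,t,\dots,t^{e-1}$. Consequently
\begin{equation}\label{prep}
\Psi_\varepsilon(f')=q_\varepsilon\,\omega_\varepsilon,
\end{equation}
where $\omega_\varepsilon$ is a unit and $q_\varepsilon\in L[[\varepsilon]][t]$ is monic and reduces to $q$. For the same reason, $L[[\varepsilon]][t]$ and $\Gamma_L[[\varepsilon]]$ have the same quotient by any product of powers of $t$ and $q_\varepsilon$. We can therefore write
\begin{equation}\label{div}
\Psi_\varepsilon(x_{n+1})=u_{n+1}+\rho_\varepsilon+tq_\varepsilon^2\eta_\varepsilon,
\end{equation}
with $\rho_\varepsilon$ a polynomial in $t$ of degree at most $2e$. Modulo $\varepsilon$ we have $\rho_\varepsilon\equiv0$ and $\eta_\varepsilon\equiv\eta$. Put
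\[ u_\varepsilon=\bigl(\Psi_\varepsilon(x_1),\dots,\Psi_\varepsilon(x_n),\,u_{n+1}+\rho_\varepsilon\bigr). \]
This tuple differs from $\Psi_\varepsilon(x)$ only in the last entry, and there by a multiple of $tq_\varepsilon^2$. By (\ref{prep}) and Taylor's formula, $(q_\varepsilon,u_\varepsilon)$ satisfies (H1)--(H3).

We obtain an $A$-morphism $\Spec L[[\varepsilon]]\to H$ which sends the closed point to the generic point of the component $H_1$. Since $L[[\varepsilon]]$ is reduced, it comes from a homomorphism $F(H_1)\to L[[\varepsilon]]$. The linear term in $\varepsilon$ is an $F$-derivation $\delta:F(H_1)\to L$, and $\delta(u_j)=\xi(x_j)$ for $j\leq n$.

We claim that $\delta(\mO(H_1))\subset R$. The linear terms of (\ref{prep}) and (\ref{div}) give
\begin{align*}
\xi(f')&\equiv\omega_0\,\delta(q) \bmod q,\\
\xi(x_{n+1})&\equiv\delta(u_{n+1})+2tq\,\delta(q)\,\eta \bmod tq^2.
\end{align*}
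Here $\xi$ takes values in $\Gamma_R$, $\eta\in\Gamma_R$, and $\omega_0$ is a unit of $\Gamma_R$. As $\deg\delta(q)<e$, the first congruence shows that $\delta(q)\in R[t]$. As $\deg\delta(u_{n+1})\leq2e$, the second shows that $\delta(u_{n+1})\in R[t]$. The $A$-algebra $\mO(H_1)$ is generated by the coefficients of $q$ and $u$ and by the inverse of the resultant of $tq$ and $w$, which is a unit of $R$. This proves the claim. By (\ref{chain}) we may take $c_i=\delta(\tau_i)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{generic}]
Let $\psi^*$ be the component of $\Psi$ in the factor $k[[\varpi,t]]$ of $\Gamma_R$. By Lemma~\ref{newton}, $\psi$ is a good wedge at $y$. Property (1) holds because $u_1,\dots,u_n$ are polynomials in $t$ and $\mO(Y)$ is integral over $\CC[x_1,\dots,x_n]$.

Modulo $t$ the homomorphism $\psi^*$ takes values in $A$, so $\partial\circ\psi^*\in tM$ for all $\partial\in\Der_\kappa(k)$. Conversely, let $\xi\in tM$, and extend it by zero on the complementary factor of $\Gamma_R$. After subtracting $t^2$ times a $\Gamma_R$-combination of the derivations $(f')^3\partial/\partial x_j$, we may assume that the $\xi(x_j)$, $j\leq n$, are polynomials of degree less than $\deg(t^2q^3)=3e+2$. Then Lemma~\ref{tangent} applies. Since $\psi^*f'\neq0$, an element of $M$ is determined by its values on $x_1,\dots,x_n$. Hence the original $\xi$ is congruent to $\sum c_i\,\partial_i\circ\psi^*$ modulo $t^2M$. Nakayama's lemma gives (2).
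\end{proof}

\section{Boundedness Theorem}
We begin with klt varieties.

\begin{Thm}\label{klt}
Let $Y$ be a klt variety and $y\in Y$ a point of codimension $c$. There is a divisor $E$ over $Y$ with center $y$ such that $p_E(\sigma)\leq\sum_j\min(r_j,c)$ for every tensor $\sigma$ of type $(r_1,\dots,r_l)$ which is regular at $y$.
\end{Thm}
\begin{proof}
We may assume that $Y$ is affine. Apply Proposition~\ref{generic} to the wedge of Proposition~\ref{wedge}. The resulting field $k$ has finite transcendence degree over $\CC$. Let $\gamma:\Spec k[[t]]\to Y$ be the restriction of $\psi$ to $\varpi=0$. Its generic point maps to $Y_{reg}$.

The module $M$ is the dual of $\psi^*\Omega^1_Y$. It is reflexive over a regular local ring of dimension two, hence free, and on the punctured spectrum it is $\psi^*T_Y$. Thus $M_0=M/\varpi M$ is a $k[[t]]$-lattice in the $n$-dimensional space $\Der_\CC(\mO(Y),k((t)))$. Let $N\subset M_0$ be the submodule generated by all $\partial\circ\gamma^*$ with $\partial\in\Der_\CC(k)$. Proposition~\ref{generic}(2) gives $tM_0\subset N$. Reduction modulo $t$ maps $N/tM_0$ onto the space of $\CC$-derivations from the residue field of $y$ to $k$, which has dimension $n-c$. Hence $M_0$ has a basis $e_1,\dots,e_n$ with
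\begin{equation}\label{basis}
te_1,\dots,te_c,\ e_{c+1},\dots,e_n\in N.
\end{equation}

The elements of $N$ kill the kernel of $\gamma^*$ and span an $n$-dimensional space. So the kernel is zero, and $\gamma^*$ embeds $K$ in $k((t))$. The compositum $K'$ of $K$ and $k(t)$ is algebraic over $k(t)$ by Proposition~\ref{generic}(1), and the $t$-adic valuation on $K'$ has residue field $k$. The restriction of this valuation to $K$ is discrete and has center $y$. Its residue field has transcendence degree at least
\[ \trdeg(k/\CC)-\trdeg(K'/K)=n-1. \]
By \cite{km98}, Lemma 2.45, the restriction equals $a\cdot\ord_E$ for a divisor $E$ over $Y$ and an integer $a\geq1$.

Let $z_1,\dots,z_n\in\mO_E$ be local coordinates with $E=\{z_1=0\}$. For $\partial\in\Der_\CC(k)$, the series $\partial(\gamma^*z_1)/\gamma^*z_1$ and $\partial(\gamma^*z_i)$ lie in $k[[t]]$. This means that
\begin{equation}\label{incl}
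N\subset\Theta_E\otimes_{\mO_E}k[[t]].
\end{equation}

Now let $\sigma$ be regular at $y$. Since $\psi$ is good, $\sigma$ pulls back to a section of $\bigotimes_j\bigwedge^{r_j}M$ over the punctured spectrum. This section extends over the closed point because $M$ is free. Restricting to $\varpi=0$, we find $\sigma\in\bigotimes_j\bigwedge^{r_j}M_0$. Put $\mu=\sum_j\min(r_j,c)$. By (\ref{basis}) and (\ref{incl}), the coordinates of $t^\mu\sigma$ with respect to a basis of $\Theta_E$ lie in $k[[t]]$. Therefore $a\,p_E(\sigma)\leq\mu$, and so $p_E(\sigma)\leq\mu$.
\end{proof}

\subsection{Arbitrary singularities}
Outside the klt case we do not look for a wedge on $X$ itself. We use instead a birational model on which tensors acquire no poles.

\begin{Prop}\label{model}
Let $X$ be a normal projective variety. There is a projective birational morphism $\pi:Y\to X$, with $Y$ klt and $\QQ$-factorial, such that for every open set $U\subset X$ a tensor regular on $U$ is regular on $\pi^{-1}(U)$.
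\end{Prop}
\begin{proof}
We may assume that $n\geq2$.

\medskip
\noindent{\bf Step 1:} Construction of $Y$.

Take a resolution of $X$ whose reduced exceptional divisor is snc, and run the MMP for this pair over $X$ with scaling of an ample divisor \cite{bchm}. After finitely many steps we reach a $\QQ$-factorial dlt pair $(Y,B)$ such that $K_Y+B$ lies in the closure of the movable cone of $Y$ over $X$ (\cite{fu11}, Theorem 2.3). Here $B$ is the reduced exceptional divisor of $\pi:Y\to X$, and $Y$ is klt.

Let $\sigma$ be regular on $U$, and put $P=\sum p_S(\sigma)S$, the sum being over the components $S$ of $B$ which meet $\pi^{-1}(U)$. It suffices to prove that $P\leq0$.

\medskip
\noindent{\bf Step 2:} Let $S$ be such a component, $V$ a very general fiber of the Stein factorization of $S\to\pi(S)$, and $C\subset V$ a general complete intersection curve. Then $P\cdot C\geq0$.

We use the notation of Proposition~\ref{stack}. The pair $(V,D|_V)$ is dlt of positive dimension, and the corresponding fiber $\mV$ of $\mS$ is a root stack of it. A relatively movable divisor restricts to an effective class on a general fiber. So $K_V+D|_V=(K_Y+B)|_V$ is pseudo-effective.

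Near $\mV$ the tensor $\sigma$ is a section of $T_\mY(-\log\mB)^{\otimes m}\otimes\mO_\mY(P)$, where $m=\sum r_j$. By the definition of $P$ this section does not vanish identically on $\mS$, hence not on $\mV$. By Proposition~\ref{stack}(3) and generic smoothness, $T_\mY(-\log\mB)|_\mV$ has a filtration whose graded pieces are $T_\mV(-\log\mD)$ and trivial bundles. Thus $T_\mV(-\log\mD)^{\otimes j}\otimes\mO_\mV(P)$ has a nonzero section for some $j\geq0$, and Corollary~\ref{semi} gives $P\cdot C\geq0$.

\medskip
\noindent{\bf Step 3:} The divisor $-P$ is effective.

Write $P=P^+-P^-$ with $P^+,P^-$ effective and without common components, and suppose that $P^+\neq0$. Let $d\leq n-2$ be the dimension of $\pi(\Supp P^+)$. Cut $Y$ by the pull backs of $d$ general hyperplane sections of $X$ and by $n-2-d$ general hyperplane sections of $Y$. The result is a normal surface $\Sigma$, generically finite over its image in $X$. On it $P^+$ restricts to a nonzero effective divisor which is contracted by $\pi$ and has no component in common with $P^-|_\Sigma$. The Hodge index theorem gives
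\[ P\cdot P^+\cdot\Sigma\leq(P^+|_\Sigma)^2<0. \]
On the other hand, $P^+\cdot\Sigma$ is numerically a positive combination of curves as in Step 2. This is a contradiction.
\end{proof}

\begin{Thm}\label{tensor}
Let $X$ be a normal variety and $x\in X$ a point of codimension $c$. There is a divisor $E$ over $X$ with center $x$ such that $p_E(\sigma)\leq\sum_j\min(r_j,c)$ for every tensor $\sigma$ of type $(r_1,\dots,r_l)$ which is regular at $x$.
\end{Thm}
\begin{proof}
Replace $X$ by a normal projective compactification of an affine neighborhood of $x$, and take $Y$ as in Proposition~\ref{model}. A point $y\in Y$ mapping to $x$ has codimension at most $c$, and every tensor regular at $x$ is regular at $y$. Apply Theorem~\ref{klt} at $y$.
\end{proof}

\subsection{Foliations}

\begin{Thm}\label{adj}
Let $(\mF,\Delta,\lambda)$ be an adjoint foliated structure of rank $r$ on a normal variety $X$, and let $x\in X$ be a point of codimension $c$. Then
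\[ \mld_x(\mF,\Delta,\lambda)\leq\lambda\min(r,c)+(1-\lambda)c, \]
and the inequality is strict if $x\in\Supp\Delta$.
\end{Thm}
\begin{proof}
Put $\mF_1=\mF$, $\mF_2=T_X$, $\lambda_1=\lambda$ and $\lambda_2=1-\lambda$. After shrinking $X$ to an affine neighborhood of $x$ we can write
\begin{equation}\label{lin}
\lambda_1K_{\mF_1}+\lambda_2K_{\mF_2}+\Delta=\sum_ib_i\dv(h_i)
\end{equation}
with $b_i\in\RR$ and $h_i\in K^*$. Let $\pi:Y\to X$ be the restriction of the model given by Proposition~\ref{model} for a normal projective compactification of $X$. Then
\[ \Delta_Y=\sum_ib_i\dv_Y(h_i)-\lambda_1K_{\mF_{1,Y}}-\lambda_2K_{\mF_{2,Y}}. \]

We claim that $\Delta_Y\geq0$. Regard $\lambda_1,\lambda_2$, the $b_i$ and the coefficients of $\Delta$ as variables. The solutions of (\ref{lin}) with $\lambda_1,\lambda_2\geq0$ and $\Delta\geq0$ form a rational polyhedral cone, and $\Delta_Y$ depends linearly on them. So it is enough to prove the claim for integral solutions. For these, the tensor
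\[ \prod_ih_i^{b_i}\cdot\theta_{\mF_1}^{\otimes\lambda_1}\otimes\theta_{\mF_2}^{\otimes\lambda_2} \]
is regular on $X$ by Lemma~\ref{dict}(1). It is then regular on $Y$, and the same lemma gives $\Delta_Y\geq0$.

Choose $y\in Y$ with $\pi(y)=x$. If $x\in\Supp\Delta$, choose it on the strict transform of $\Delta$. Its codimension is at most $c$. Let $E$ be the divisor given by Theorem~\ref{klt} at $y$. Since $Y$ is $\QQ$-factorial, Corollary~\ref{index} shows that
\[ a(E;\mF_{1,Y},0)\leq\min(r,c),\qquad a(E;\mF_{2,Y},0)\leq c. \]
Finally,
\[ a(E;\mF,\Delta,\lambda)=\lambda_1\,a(E;\mF_{1,Y},0)+\lambda_2\,a(E;\mF_{2,Y},0)-\ord_E\Delta_Y. \]
The number $\ord_E\Delta_Y$ is nonnegative, and it is positive if $x\in\Supp\Delta$.
\end{proof}

Setting $\lambda=1$ gives the foliated form of Shokurov's conjecture.

\begin{Thm}\label{fol}
Let $(\mF,\Delta)$ be a foliated pair of rank $r$ on a normal variety $X$, and let $x\in X$ be a point of codimension $c$. Then $\mld_x(\mF,\Delta)\leq\min(r,c)$, and the inequality is strict if $x\in\Supp\Delta$. \qed
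\end{Thm}

\begin{thebibliography}{GKKP11}

\bibitem[BCHM10]{bchm} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[CP19]{cp19} F. Campana, M. P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019), 1--49.

\bibitem[C et al24]{c24} P. Cascini, J. Han, J. Liu, F. Meng, C. Spicer, R. Svaldi, L. Xie, \emph{Minimal model program for algebraically integrable adjoint foliated structures}, preprint arXiv:2408.14258.

\bibitem[CS21]{cs21} P. Cascini, C. Spicer, \emph{MMP for co-rank one foliations on threefolds}, Invent. Math. 225 (2021), 603--690.

\bibitem[CT09]{ct09} J.-C. Chen, H.-H. Tseng, \emph{Cone theorem via Deligne--Mumford stacks}, Math. Ann. 345 (2009), 525--545.

\bibitem[CT26]{ct26} J.-C. Chen, H.-H. Tseng, \emph{On rational curves relative to a divisor}, preprint arXiv:2611.05809.

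\bibitem[Ch21]{ch21} Y.-A. Chen, \emph{Log canonical foliation singularities on surfaces}, preprint arXiv:2104.00591.

\bibitem[Co26]{co26} M. Corr\^ea, \emph{Foliated and Mather--Jacobian discrepancies via tangential arcs}, preprint arXiv:2607.01809.

\bibitem[Dr02]{dr02} V. Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, preprint math.AG/0203263.

\bibitem[EM04]{em04} L. Ein, M. Musta\c{t}\u{a}, \emph{Inversion of adjunction for local complete intersection varieties}, Amer. J. Math. 126 (2004), 1355--1365.

\bibitem[EMY03]{emy03} L. Ein, M. Musta\c{t}\u{a}, T. Yasuda, \emph{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. 153 (2003), 519--535.

\bibitem[Fu11]{fu11} O. Fujino, \emph{Semi-stable minimal model program for varieties with trivial canonical divisor}, Proc. Japan Acad. Ser. A 87 (2011), 25--30.

\bibitem[GKKP11]{gkkp} D. Greb, S. Kebekus, S. Kov\'acs, T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011), 87--169.

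\bibitem[Hi77]{hi77} H. Hironaka, \emph{Stratification and flatness}, in Real and complex singularities (Oslo, 1976), 199--265, Sijthoff and Noordhoff, 1977.

\bibitem[K et al92]{k92} J. Koll\'ar et al, \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque 211, 1992.

\bibitem[Ko13]{ko13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Mathematics 200, Cambridge University Press, 2013.

\bibitem[KM98]{km98} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics 134, Cambridge University Press, 1998.

\bibitem[La26]{la26} A. Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, preprint arXiv:2611.30971.

\bibitem[LJ80]{lj80} M. Lejeune-Jalabert, \emph{Arcs analytiques et r\'esolution minimale des singularit\'es des surfaces quasi-homog\`enes}, Lecture Notes in Mathematics 777, 303--336, Springer-Verlag, 1980.

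\bibitem[LMX24]{lmx24} J. Liu, F. Meng, L. Xie, \emph{Complements, index theorem, and minimal log discrepancies of foliated surface singularities}, Eur. J. Math. 10 (2024).

\bibitem[Mc08]{mc08} M. McQuillan, \emph{Canonical models of foliations}, Pure Appl. Math. Q. 4 (2008), 877--1012.

\bibitem[Na16]{na16} Y. Nakamura, \emph{On semi-continuity problems for minimal log discrepancies}, J. Reine Angew. Math. 711 (2016), 167--187.

\bibitem[Sh88]{sh88} V. V. Shokurov, \emph{Problems about Fano varieties}, in Birational geometry of algebraic varieties: open problems (Katata, 1988), 30--32.

\bibitem[Vi89]{vi89} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989), 613--670.

\bibitem[XuC14]{xu14} C. Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. 150 (2014), 409--414.

\bibitem[XuZ26]{zx26} Z. Xu, \emph{Free rational curves on singular Fano varieties}, preprint arXiv:2611.30137.

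\end{thebibliography}
\end{document}
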